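# The systematic-scan Gibbs sampler mixes in κ² log² d sweeps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the worst-case convergence rate of the systematic-scan Gibbs sampler for log-smooth targets under isoperimetry. Suppose the potential is $L$-smooth, the target satisfies a log-Sobolev inequality with constant $\alpha$, and its $n$ full conditionals satisfy one with constant $m$. Then each sweep, in any order, contracts relative entropy by the factor $1-c\,\alpha m/(L^2\log^2 n)$. Under Poincaré inequalities the same holds for the $\chi^2$-divergence. A Gaussian example shows that this rate, including the squared logarithm, is optimal. Previous general bounds were polynomial in the dimension, even for strongly log-concave targets. For smooth log-concave targets we also show that a sweep contracts in $L^2$ at least as fast as the Gauss–Seidel iteration for the worst Hessian of the potential.

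## 1. Introduction

### Setting

Write $\mathbb R^d=\mathbb R^{d_1}\times\dots\times\mathbb R^{d_n}$ with $n\ge2$, and put $\ell=\lceil\log_2 n\rceil$. The target is a probability measure

$$\pi(dx)\propto\exp\Big(-V(x)-\sum_{k=1}^n u_k(x_k)\Big)dx,\tag{1}$$

where $\nabla V$ is $L$-Lipschitz and each $u_k:\mathbb R^{d_k}\to\mathbb R$ is convex. The function $V$ need not be convex. The $u_k$ may be zero, or nonsmooth as in a lasso prior.

The kernel $P_k$ resamples block $k$ from the full conditional $\pi(\cdot\mid x_{-k})$. One *sweep* of the systematic-scan Gibbs sampler is $S=P_1\cdots P_n$. The random-scan kernel is $\frac1n\sum_kP_k$.

We say that a measure $\mu$ satisfies

- $\mathrm{PI}(\alpha)$ if $\alpha\operatorname{Var}_\mu f\le \mathbb E_\mu|\nabla f|^2$ for all smooth $f$;
- $\mathrm{LSI}(\alpha)$ if $\alpha\operatorname{Ent}_\mu f^2\le2\,\mathbb E_\mu|\nabla f|^2$ for all smooth $f$;
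- $\mathrm T_2(\alpha)$ if $\alpha W_2^2(\nu,\mu)\le2\,\mathrm{KL}(\nu\|\mu)$ for all $\nu$.

It is classical that $\alpha$-strong log-concavity implies $\mathrm{LSI}(\alpha)$, and that $\mathrm{LSI}(\alpha)\Rightarrow\mathrm T_2(\alpha)\Rightarrow\mathrm{PI}(\alpha)$ [OV].

### Best previous results

Take $n=d$ and $u_k=0$ in this discussion.

*Under isoperimetry.* Goyal, Deligiannidis and Kantas [GDK] assume that $\pi$ satisfies $\mathrm{PI}(\alpha)$ and that its conditionals satisfy $\mathrm{PI}(m)$. With $\Lambda=L^2/(\alpha m)$, they show that the lazy systematic scan mixes from a warm start in $O(\Lambda^2d^4)$ sweeps. Under a Cheeger inequality, their dimension dependence improves to $d^2$.

*Under strong log-concavity.* For condition number $\kappa$, Ascolani, Lavenant and Zanella [ALZ] proved that the random scan contracts entropy by $1-1/(\kappa d)$ per update. They leave the systematic scan open, and expect it to be worse (their Remark 1.1). Combining their theorem with the comparisons between scans in [GM, Kw] gives a $\chi^2$ contraction rate of order $1/(\kappa d^2)$ per sweep. The factor $d^2$ in these comparisons cannot be improved for general targets.

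*Under special structure.* Better bounds are known for two blocks (see [ALZ]), under Dobrushin's condition [WW], and for discrete models with bounded interaction degree [BR]. For Gaussian targets, the sampler is governed by the Gauss–Seidel iteration [Am, RS], whose worst case is studied in [Os, SY].

To my knowledge, no entropy contraction and no polylogarithmic bound on the number of sweeps was known for general strongly log-concave targets with $n\geq 3$ blocks.

### New results

The main theorem also allows inexact updates, as in Metropolis-within-Gibbs. Let $\mathsf D$ denote $\mathrm{KL}$ or $\chi^2$, and let $\theta\in(0,1]$. Call a kernel $K_k$ a *$\theta$-update* if it changes only block $k$ and, for each $x_{-k}$, the induced kernel $K$ on that block satisfies

$$\mathsf D\big(\mu K\,\|\,\pi(\cdot\mid x_{-k})\big)\le(1-\theta)\,\mathsf D\big(\mu\,\|\,\pi(\cdot\mid x_{-k})\big)\quad\text{for all }\mu .$$

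Such a kernel preserves $\pi$. The Gibbs update $P_k$ has $\theta=1$.

**Theorem 1.** *Let $\pi$ be as in (1), and let $0<\alpha,m\le L$. Assume one of the following.*

*(a) $\pi$ satisfies $\mathrm{LSI}(\alpha)$, every full conditional satisfies $\mathrm T_2(m)$, and $\mathsf D=\mathrm{KL}$.*

*(b) $\pi$ satisfies $\mathrm{PI}(\alpha)$, every full conditional satisfies $\mathrm{PI}(m)$, and $\mathsf D=\chi^2$.*

*If $K_1,\dots,K_n$ are $\theta$-updates, then for every probability measure $\nu$,*

$$\mathsf D(\nu K_1\cdots K_n\,\|\,\pi)\le\Big(1-\frac{\theta\,\alpha m}{2^{11}L^2\ell^2}\Big)\,\mathsf D(\nu\|\pi).$$

The condition $\alpha,m\le L$ can always be arranged by increasing $L$. The hypotheses do not involve the order of the blocks, so the order may change from sweep to sweep.

Under the hypotheses of [GDK] stated above, part (b) replaces $\Lambda^2d^4$ by $\Lambda\log^2d$ and removes laziness.

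Part (a) also removes the warm start. Suppose $u_k=0$ and $|\nabla V(x_0)|^2\le Ld$, and let $\nu=N(x_0,L^{-1}\mathrm{Id})$. The log-Sobolev inequality gives

$$\mathrm{KL}(\nu\|\pi)\le\tfrac1{2\alpha}\mathbb E_\nu|\nabla V(X)-L(X-x_0)|^2\le 5Ld/\alpha .$$

Hence $O\big(\Lambda\log^2n\,\log\frac{5Ld}{\alpha\zeta}\big)$ sweeps reach $\mathrm{KL}\le\zeta$. For a strongly log-concave target, $\Lambda\le\kappa^2$.

The rate in Theorem 1 is optimal up to the constant.

**Theorem 2.** *Let $n=d$ exceed a universal constant, and let $2\le\kappa\le d^{1/20}$. There are a Gaussian target $\mu=N(0,A^{-1})$ with $\mathrm{Id}\preceq A\preceq\kappa\,\mathrm{Id}$, and a translate $\nu$ of $\mu$ with $\mathrm{KL}(\nu\|\mu)=\frac12$ and $\chi^2(\nu\|\mu)=e-1$, such that*

$$\mathrm{KL}(\nu S^t\|\mu)\ge\tfrac14\quad\text{and}\quad\|\nu S^t-\mu\|_{\rm TV}\ge\tfrac14\qquad\text{for all }t\le10^{-5}\kappa^2\log^2d .$$

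Among smooth log-concave targets, Gaussians are exactly the worst case in $L^2$. For a positive definite matrix $H$, let $N_H$ be its lower triangular part, including the diagonal. The Gauss–Seidel matrix is $G_H=\mathrm{Id}-N_H^{-1}H$. Let $\|G_H\|_H$ be its operator norm for $|x|_H^2=x^{\top}Hx$.

**Theorem 3.** *Let $n=d$ and $\pi\propto e^{-U}$, where $U\in C^2$ has a bounded, everywhere positive definite Hessian $H(x)$. Then for every $\nu$,*

$$\chi^2(\nu S\|\pi)\le\sup_x\|G_{H(x)}\|_{H(x)}^2\;\chi^2(\nu\|\pi).$$

*For every Gaussian target the constant is the best possible.*

For completeness we also record the random-scan bound, which needs no hypothesis on the conditionals.

**Proposition 4.** *Let $\pi$ be as in (1), and let $\alpha\le L$. Under $\mathrm{LSI}(\alpha)$, one random-scan update contracts $\mathrm{KL}$ by the factor $1-\alpha/(9Ln)$. Under $\mathrm{PI}(\alpha)$ the same holds for $\chi^2$.*

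Under a Poincaré inequality, [GDK] obtain a spectral gap of order $(d\log d)^{-5}$ for this chain. Proposition 4 is a short combination of [ALZ] with the localization method of [CE, CCSW]. Related results for hit-and-run chains appear in [KV, LO].

### Method

We do not follow the trajectory of the chain. Instead, we couple the $n+1$ intermediate laws of a sweep so that each block moves once, and as little as possible. The total squared displacement is then controlled by the entropy lost in the sweep.

Next we condition on a noisy observation of the final state, which makes the target strongly log-concave, and recurse over dyadic intervals of blocks. At noise variance $\varepsilon/L$, a direct recursion on entropy loses a factor $1+O(\varepsilon)$ per level. We add a correction built from the Knothe map, which reduces the loss to $1+O(\varepsilon^2)$. This yields the sharp power of the logarithm.

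Knothe maps were first used for the Gibbs sampler in [ALZ]. The Gaussian conditioning comes from [CE, CCSW]. The dyadic splitting is modelled on the Rademacher–Menshov argument for triangular truncation of matrices, which is the source of the logarithm for Gauss–Seidel [Os].

## 2. Tools

For $\mathsf D\in\{\mathrm{KL},\chi^2\}$ and $\gamma_s=N(0,s\,\mathrm{Id})$, put

$$e^{\mathsf D}_k(\nu)=\mathsf D(\nu\|\pi)-\mathsf D(\nu_{-k}\|\pi_{-k}),\qquad J^{\mathsf D}_s(\nu)=\mathsf D(\nu\|\pi)-\mathsf D(\nu*\gamma_s\|\pi*\gamma_s),$$

where $\nu_{-k}$ is the marginal of $x_{-k}$. We omit the superscript when $\mathsf D=\mathrm{KL}$. By the chain rule,

$$e_k(\nu)=\mathbb E_\nu\,\mathrm{KL}\big(\nu(\cdot\mid X_{-k})\,\|\,\pi(\cdot\mid X_{-k})\big),\qquad J_s(\nu)=\mathbb E_{w\sim\nu*\gamma_s}\mathrm{KL}(\nu_w\|\pi_w).$$

Here $\nu_w(dx)\propto e^{-|x-w|^2/2s}\nu(dx)$, and likewise for $\pi_w$.

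We use two published facts. First, by the forward step in the analysis of the proximal sampler [CCSW], convolving both arguments with $\gamma_s$ contracts $\mathsf D(\nu\|\pi)$ by the factor $(1+\alpha s)^{-1}$. This holds for $\mathrm{KL}$ if $\pi$ satisfies $\mathrm{LSI}(\alpha)$, and for $\chi^2$ if $\pi$ satisfies $\mathrm{PI}(\alpha)$. Equivalently,

$$\mathsf D(\nu\|\pi)\le\Big(1+\frac1{\alpha s}\Big)J^{\mathsf D}_s(\nu).\tag{2}$$

Second, if $\mu$ satisfies $\mathrm{PI}(m)$, then [Liu]

$$W_2^2(\nu,\mu)\le\tfrac2m\,\chi^2(\nu\|\mu).\tag{3}$$

**Knothe maps** (see [BKM]). Call a law on $\mathbb R^p$ *regular* if it has an almost everywhere positive density. Given regular $\mu$ and $\nu$, there is an almost everywhere unique map $T$ that pushes $\mu$ to $\nu$, such that $T_i$ depends only on $x_1,\dots,x_i$ and is strictly increasing in $x_i$. This is the *Knothe map*.

It is built from conditional distribution functions, so it depends measurably on parameters. It can be taken to be a bijection with $T_i$ locally absolutely continuous in $x_i$. The change of variables formula holds with $\operatorname{Jac}T=\prod_i\partial_iT_i$, which is positive almost everywhere.

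By uniqueness, inverses and compositions of Knothe maps are Knothe maps. Also, a Knothe map sends any regular law to a regular law, and it is the Knothe map between these two laws.

The next lemma is Talagrand's inequality for the Knothe map [Ta, BKM]. We give a proof that covers nonsmooth potentials.

**Lemma 5.** *Let $\mu=e^{-\phi}dx$, with $\phi:\mathbb R^p\to\mathbb R$ $\lambda$-strongly convex. Let $T$ be the Knothe map from $\mu$ to a regular law $\nu$. Then $\mathbb E_\mu|T(X)-X|^2\le\frac2\lambda\mathrm{KL}(\nu\|\mu)$.*

*Proof.* Assume the right side is finite. For $t\in(0,1]$, let $T^t=(1-t)\,\mathrm{id}+tT$ and $F_t=\phi\circ T^t-\phi-\log\operatorname{Jac}T^t$. Changing variables gives $\mathbb E_\mu e^{-F_t}=1$ and $\mathbb E_\mu F_1=\mathrm{KL}(\nu\|\mu)$. Strong convexity of $\phi$ and concavity of the logarithm give

$$F_t(x)\le tF_1(x)-\tfrac\lambda2t(1-t)|T(x)-x|^2 .$$

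By Jensen's inequality, the right side has nonnegative expectation. Divide by $t$ and let $t\to0$. ∎

## 3. The sweep inequality

Call $\nu$ *tame* if $d\nu/d\pi$ is bounded above and below by positive constants. The following inequality is the core of the paper. It uses no isoperimetry.

**Proposition 6.** *Let $\pi$ be as in (1), and let $s=1/(6L\sqrt\ell)$. Let $X^0,\dots,X^n$ be random vectors with tame laws $\nu_0,\dots,\nu_n$, such that $X^k$ and $X^{k-1}$ agree outside block $k$. Then*

$$J_s(\nu_n)\le2\sum_{k=1}^ne_k(\nu_k)+\frac{3\ell}{s}\,\mathbb E|X^n-X^0|^2 .\tag{4}$$

*Proof.* Assume the right side is finite. After rescaling space by $\sqrt s$, we may suppose that $s=1$ and that $\nabla V$ is $\varepsilon$-Lipschitz, where

$$\varepsilon=\frac1{6\sqrt\ell}\le\frac16 .$$

Put $Y=X^n$. Then $X^k$ agrees with $Y$ on blocks $1,\dots,k$ and with $X^0$ on the other blocks. Let $W=Y+\xi$, where $\xi$ is a standard Gaussian vector independent of $(X^0,\dots,X^n)$.

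**Step 1: a corrected entropy for each interval.** For an interval of blocks $I=(a,b]$, note that $X^b_I=Y_I$. Define

$$\mathcal C_I=(X^b_{-I},W_I),\qquad V_I(y)=V(y,X^b_{-I}),\qquad\psi_I(y)=\sum_{k\in I}\Big(u_k(y_k)+\tfrac12|y_k-W_k|^2\Big).$$

Let $\pi_I\propto e^{-V_I-\psi_I}$. This is a $\mathcal C_I$-measurable, $(1-\varepsilon)$-strongly log-concave density on the blocks in $I$. Let $\nu_I=\mathrm{Law}(Y_I\mid\mathcal C_I)$. By tameness, $\nu_I$ is regular and $d\nu_I/d\pi_I$ is uniformly bounded.

Let $T_I$ be the Knothe map from $\nu_I$ to $\pi_I$, with coordinates listed in block order, and let $Z^I=T_I(Y_I)$. Put

$$\beta_I(z,y)=V_I(z)-V_I(y)-\langle\nabla V_I(y),z-y\rangle,$$

so that $|\beta_I(z,y)|\le\frac\varepsilon2|z-y|^2$. Finally, define

$$E_I=\mathbb E\,\mathrm{KL}(\nu_I\|\pi_I),\qquad r_I^2=\mathbb E|Z^I-Y_I|^2,\qquad\Phi_I=E_I+\mathbb E\,\beta_I(Z^I,Y_I).$$

Lemma 5, applied to $T_I^{-1}$, gives $r_I^2\le\frac{12}5E_I$. Hence $|\Phi_I-E_I|\le\frac\varepsilon2r_I^2\le\frac15E_I$, and so

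$$\tfrac45E_I\le\Phi_I\le\tfrac65E_I,\qquad r_I^2\le3\Phi_I .\tag{5}$$

For a possibly random Knothe map $T$ on the blocks in $I$, define the random variable

$$g_I(T)=\log\operatorname{Jac}T(Y_I)+\psi_I(Y_I)-\psi_I(T(Y_I))-\big\langle\nabla_IV(X^b),\,T(Y_I)-Y_I\big\rangle .\tag{6}$$

Suppose $T$ pushes a density $p$ to a density $q$. Then $p=(q\circ T)\operatorname{Jac}T$ almost everywhere, so

$$g_I(T)=\log\frac p{\pi_I}(Y_I)-\log\frac q{\pi_I}(T(Y_I))+\beta_I(T(Y_I),Y_I).\tag{7}$$

Taking $p=\nu_I$ and $q=\pi_I$ shows that $\mathbb E\,g_I(T_I)=\Phi_I$.

**Step 2: stability under side information.** Let $R$ be a random vector such that $p=\mathrm{Law}(Y_I\mid\mathcal C_I,R)$ is regular and the conditional mutual information $\iota=\mathrm{MI}(Y_I;R\mid\mathcal C_I)$ is finite. Let $T$ be any $(\mathcal C_I,R)$-measurable Knothe map with $\mathbb E|T(Y_I)-Y_I|^2<\infty$. We claim that $g_I(T)$ has integrable positive part, and that

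$$\mathbb E\,g_I(T)\le(1+6\varepsilon^2)\,\Phi_I+2\iota .\tag{8}$$

Write $Z=Z^I$ and $Z'=T(Y_I)$. Put $q=\mathrm{Law}(Z'\mid\mathcal C_I,R)$ and $h=\mathbb E\,\mathrm{KL}(q\|\pi_I)$. The chain rule gives $\mathbb E\,\mathrm{KL}(p\|\pi_I)=E_I+\iota$. So (7) shows that the positive part is integrable, and that

$$\mathbb E\,g_I(T)=E_I+\iota-h+\mathbb E\,\beta_I(Z',Y_I).\tag{9}$$

We may assume $h<\infty$.

Let $Z''$ be the image of $Y_I$ under the Knothe map from $p$ to $\pi_I$. Conditionally on $(\mathcal C_I,R)$, the vector $Z''$ has law $\pi_I$, and both $Z'$ and $Z$ are images of $Z''$ under Knothe maps.

Given $\mathcal C_I$, the vector $Z$ has law $\pi_I$ and is in bijection with $Y_I$. Therefore

$$\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(Z\mid\mathcal C_I,R)\,\|\,\pi_I\big)=\mathrm{MI}(Z;R\mid\mathcal C_I)=\iota .$$

Two applications of Lemma 5 give

$$\mathbb E|Z'-Z''|^2\le\frac{2h}{1-\varepsilon},\qquad\mathbb E|Z-Z''|^2\le\frac{2\iota}{1-\varepsilon}.$$

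With $\sigma^2=\mathbb E|Z'-Z|^2$, it follows that $h+\iota\ge\frac{1-\varepsilon}4\sigma^2$.

Next,

$$\beta_I(Z',Y_I)-\beta_I(Z,Y_I)=\beta_I(Z',Z)+\langle\nabla V_I(Z)-\nabla V_I(Y_I),Z'-Z\rangle,$$

and the right side has expectation at most $\frac\varepsilon2\sigma^2+\varepsilon r_I\sigma$. Substituting these bounds into (9), with $\iota-h=2\iota-(h+\iota)$, we get

$$\mathbb E\,g_I(T)\le\Phi_I+2\iota-\frac{1-3\varepsilon}4\sigma^2+\varepsilon r_I\sigma\le\Phi_I+2\iota+2\varepsilon^2r_I^2 .$$

The last step uses $\frac{1-3\varepsilon}4\ge\frac18$. Now (8) follows from (5).

**Step 3: splitting an interval.** Write $I=(a,b]$ as the union of $A=(a,c]$ and $B=(c,b]$. Put

$$M_B=\mathbb E|Y_B-X^0_B|^2=\mathbb E|X^b-X^c|^2 .$$

By triangularity, $Z^I=(T^A(Y_A),T^B(Y_B))$. Here $T^A$ is a $\mathcal C_I$-measurable Knothe map, and $T^B$ is a $(\mathcal C_I,Y_A)$-measurable Knothe map. The log-Jacobian and $\psi_I$ are both additive over $A$ and $B$, so (6) gives

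$$g_I(T_I)=g_A(T^A)+g_B(T^B)+\big\langle\nabla_AV(X^c)-\nabla_AV(X^b),\,Z^I_A-Y_A\big\rangle .\tag{10}$$

We bound the three terms.

*The term for $B$.* Apply (8) on $B$ with $R=W_A$. The pair $(\mathcal C_B,W_A)$ contains the same variables as $(\mathcal C_I,Y_A)$, so $T^B$ is admissible. The vector $Y_A$ is part of $\mathcal C_B$, and $\xi_A$ is independent of $(\mathcal C_B,Y_B)$. Hence $p=\nu_B$ and $\iota=0$.

*The term for $A$.* Apply (8) on $A$ with $R=W_B$. The pair $(\mathcal C_A,W_B)$ contains the same variables as $(\mathcal C_I,X^0_B)$, so $T^A$ is admissible. Given $(\mathcal C_A,Y_A)$, the vector $W_B$ is a mixture of Gaussians and has a positive density. By Bayes' rule, $p$ is regular.

The law $N(X^0_B,\mathrm{Id})$ is $\mathcal C_A$-measurable. The variational bound for mutual information, followed by convexity of $\mathrm{KL}$, gives

$$\begin{aligned}\iota&\le\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(W_B\mid\mathcal C_A,Y_A)\,\|\,N(X^0_B,\mathrm{Id})\big)\\&\le\mathbb E\,\mathrm{KL}\big(N(Y_B,\mathrm{Id})\,\|\,N(X^0_B,\mathrm{Id})\big)=\tfrac12M_B .\end{aligned}$$

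*The inner product.* By (5), its expectation is at most

$$\varepsilon r_I\sqrt{M_B}\le\varepsilon^2r_I^2+\tfrac14M_B\le3\varepsilon^2\Phi_I+\tfrac14M_B .$$

Taking expectations in (10) therefore yields

$$(1-3\varepsilon^2)\Phi_I\le(1+6\varepsilon^2)(\Phi_A+\Phi_B)+\tfrac54M_B .$$

Since $(1-3\varepsilon^2)^{-1}\le e^{4\varepsilon^2}$, we conclude that

$$\Phi_I\le e^{10\varepsilon^2}\Big(\Phi_A+\Phi_B+\tfrac54M_B\Big).\tag{11}$$

**Step 4: summing over the tree.** Halve $(0,n]$ repeatedly, as evenly as possible, until only single blocks remain. The resulting tree has depth at most $\ell$, and each block lies in at most $\ell$ of the sets $B$. Also $e^{10\varepsilon^2\ell}=e^{10/36}\le\frac43$. Iterating (11) gives

$$\Phi_{(0,n]}\le\frac43\Big(\sum_k\Phi_{\{k\}}+\frac54\,\ell\,\mathbb E|X^n-X^0|^2\Big).$$

At the root, $E_{(0,n]}=J_1(\nu_n)$. At a leaf, $E_{\{k\}}\le e_k(\nu_k)$, by the chain rule for $(Y_k,W_k)$ given $X^k_{-k}$. So (5) gives

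$$J_1(\nu_n)\le2\sum_ke_k(\nu_k)+\tfrac{25}{12}\,\ell\,\mathbb E|X^n-X^0|^2,$$

which implies (4). ∎

## 4. Proofs of Theorem 1 and Proposition 4

**Proof of Theorem 1.** Let $\nu$ be tame, and put $\nu_k=\nu K_1\cdots K_k$. These laws are tame because each $K_k$ preserves $\pi$. Define

$$\delta_k=\mathsf D(\nu_{k-1}\|\pi)-\mathsf D(\nu_k\|\pi),\qquad\delta=\sum_k\delta_k=\mathsf D(\nu\|\pi)-\mathsf D(\nu_n\|\pi).$$

We will show that

$$\mathsf D(\nu_n\|\pi)\le C\delta,\qquad C=\frac{2030\,L^2\ell^2}{\theta\alpha m}.\tag{12}$$

This rearranges to $\mathsf D(\nu_n\|\pi)\le(1-\frac1{1+C})\mathsf D(\nu\|\pi)$, which implies the stated rate.

The laws $\nu_{k-1}$ and $\nu_k$ have the same marginal on $x_{-k}$. Hence $\delta_k=e_k^{\mathsf D}(\nu_{k-1})-e_k^{\mathsf D}(\nu_k)$. Moreover, $e_k^{\mathsf D}$ is an integral of conditional divergences, with weights that depend only on this marginal. For $\mathrm{KL}$ this was stated in Section 2. For $\chi^2$ the formula is

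$$e_k^{\chi^2}(\nu)=\mathbb E_\pi\Big[\Big(\frac{d\nu_{-k}}{d\pi_{-k}}\Big)^2\chi^2\big(\nu(\cdot\mid X_{-k})\,\|\,\pi(\cdot\mid X_{-k})\big)\Big].\tag{13}$$

The definition of a $\theta$-update therefore gives

$$e_k^{\mathsf D}(\nu_k)\le e_k^{\mathsf D}(\nu_{k-1})\le\delta_k/\theta .\tag{14}$$

*The coupling.* Draw $X^0\sim\nu$. Obtain $X^k$ from $X^{k-1}$ by moving only block $k$, according to a measurably chosen $W_2$-optimal coupling of $\nu_{k-1}(\cdot\mid X^{k-1}_{-k})$ and $\nu_k(\cdot\mid X^{k-1}_{-k})$. Then $X^k\sim\nu_k$.

Use the triangle inequality for $W_2$ through $\pi(\cdot\mid x_{-k})$. Then apply $\mathrm T_2(m)$ in case (a), or (3) in case (b). Since each block moves only once,

$$\mathbb E|X^n-X^0|^2\le\frac4m\sum_{k=1}^n\ \sum_{j\in\{k-1,k\}}\mathbb E_{\nu_j}\,\mathsf D\big(\nu_j(\cdot\mid X_{-k})\,\|\,\pi(\cdot\mid X_{-k})\big).\tag{15}$$

Fix $s=1/(6L\sqrt\ell)$. Then $3\ell/s=18L\ell^{3/2}$ and $1+\frac1{\alpha s}\le7L\sqrt\ell/\alpha$.

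*Case (a).* By (14), the right side of (15) is at most $8\delta/(\theta m)$. Proposition 6 gives

$$J_s(\nu_n)\le\frac{2\delta}\theta+\frac{144L\ell^{3/2}\delta}{\theta m}\le\frac{146L\ell^{3/2}\delta}{\theta m}.$$

Together with (2), this proves (12) for tame $\nu$.

Now let $\nu=f\pi$ have finite relative entropy, and let $\nu^{(j)}\propto(\min(f,j)+1/j)\,\pi$. These laws are tame and converge to $\nu$ in total variation. Their relative entropies converge by dominated convergence. The contraction passes to the limit by lower semicontinuity of $\mathrm{KL}$.

*Case (b).* Take $\nu=(1+\eta f)\pi$, where $f$ is bounded, $\pi(f)=0$, and $\eta$ is small. Then $\nu_k=(1+\eta f_k)\pi$, where $f\mapsto f_k$ is a linear contraction on both $L^\infty(\pi)$ and $L^2(\pi)$.

Every density ratio appearing in $J_s(\nu_n)$ and $e_k(\nu_k)$ is uniformly $1+O(\eta)$. For each such ratio, $\mathrm{KL}=\frac12\chi^2+O(\eta^3)$. By (13) and (14), the right side of (15) is at most $8\delta/(\theta m)+O(\eta^3)$. Multiplying (4) by $2$ gives

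$$J_s^{\chi^2}(\nu_n)\le\frac{2\delta}\theta+\frac{288L\ell^{3/2}\delta}{\theta m}+O(\eta^3).$$

Together with (2), this proves (12) up to an error $O(\eta^3)$. Both sides of (12) equal $\eta^2$ times a quadratic form in $f$, so letting $\eta\to0$ removes the error. These forms are continuous on $L^2(\pi)$. Hence (12) holds whenever $\chi^2(\nu\|\pi)<\infty$. ∎

**Proof of Proposition 4.** Take $s=1/(2L)$. The potential of $\pi_w$ is a separable convex function plus an $L$-strongly convex, $3L$-smooth function. For such a measure, [ALZ, Theorem 3.1] states that

$$\mathrm{KL}(\rho\|\pi_w)\le3\sum_k\mathbb E_\rho\,\mathrm{KL}\big(\rho(\cdot\mid X_{-k})\,\|\,\pi_w(\cdot\mid X_{-k})\big)\quad\text{for all }\rho .$$

Take $\rho=\nu_w$ and average over $w\sim\nu*\gamma_s$. By the chain rule, the $k$th term averages to at most $e_k(\nu)$. Thus $J_s(\nu)\le3\sum_ke_k(\nu)$. Linearizing as in case (b) gives the same inequality for $\chi^2$.

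Now (2) yields $\mathsf D(\nu\|\pi)\le\frac{9L}\alpha\sum_ke_k^{\mathsf D}(\nu)$. The result follows from $\mathsf D(\nu P_k\|\pi)=\mathsf D(\nu\|\pi)-e_k^{\mathsf D}(\nu)$ and convexity of $\mathsf D$. ∎

## 5. Proof of Theorem 2

In this section $\pi$ is the number $3.14\ldots$, and $C$ denotes a universal constant.

**The target.** Put $\eta=1/\kappa$, $\rho=d^{-1/4}$ and $\omega=\eta+\rho$. The function $a(t)=1+(\kappa-1)\mathbf 1_{|t|\le\eta}$ on $[-\pi,\pi]$ has Fourier coefficients

$$a_0=1+\frac{(\kappa-1)\eta}\pi\in[1,2],\qquad a_r=\frac{(\kappa-1)\sin r\eta}{\pi r}\quad(r\ne0).$$

Let $A=(a_{j-k})_{j,k\le d}$. Since $1\le a\le\kappa$, we have $\mathrm{Id}\preceq A\preceq\kappa\,\mathrm{Id}$. Write $N=N_A$ and $G=G_A$.

A Gibbs update maps a translate of $\mu$ to another translate, and it minimizes $|x|_A$ over one coordinate of the mean $x$. So a sweep replaces the mean $x$ by $Gx$, and $\|G\|_A\le1$. Also $N+N^\top=A+a_0\mathrm{Id}\succeq2\,\mathrm{Id}$, so $\|N^{-1}\|\le1$.

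**An approximate eigenvalue.** Let $b=\sum_{r\ge0}a_re^{-ir\omega}$. The Fourier series of $a$ converges at $\omega$, so $2\operatorname{Re}b-a_0=a(\omega)=1$. In particular $|b|\ge1$. Using $\sum_{r\ge1}\frac{\cos rt}r=-\log(2\sin\frac t2)$,

$$|\operatorname{Im}b|=\frac{\kappa-1}{2\pi}\log\frac{\sin(\eta+\rho/2)}{\sin(\rho/2)}\ge\frac\kappa{4\pi}\log\frac\eta\rho\ge\frac{\kappa\log d}{20\pi}.$$

Hence $\lambda=1-1/b$ satisfies

$$1\ge|\lambda|^2=1-\frac{a_0}{|b|^2}\ge1-\frac{800\pi^2}{\kappa^2\log^2d}.\tag{16}$$

**An approximate eigenvector.** Let $z=(e^{ij\omega})_{j\le d}$. The frequencies $\omega\pm\eta$ lie in $[\rho,2]$, so Abel summation gives

$$\Big|\sum_{r\ge j}a_re^{\pm ir\omega}\Big|\le\frac{C\kappa}{j\rho}\qquad(j\ge1).$$

Summing the squares over $j$ shows that $|Nz-bz|$ and $|N^\top z-\bar bz|$ are at most $C\kappa/\rho$. Since $A=N+N^\top-a_0\mathrm{Id}$, also $|Az-z|\le C\kappa/\rho$. Therefore

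$$|Gz-\lambda z|=\big|N^{-1}(b^{-1}Nz-Az)\big|\le C\kappa/\rho .$$

Extend $|\cdot|_A$ to a Hermitian norm, and let $t=\lfloor10^{-5}\kappa^2\log^2d\rfloor$. Telescoping, and using $|z|_A\ge\sqrt d$, we get

$$\frac{|G^tz-\lambda^tz|_A}{|z|_A}\le\frac{Ct\kappa^{3/2}}{\rho\sqrt d}\le Cd^{-3/40}\log^2d .$$

By (16), $|\lambda|^{2t}\ge0.9$. So $|G^tz|_A^2\ge\frac12|z|_A^2$ for large $d$. The same inequality then holds for a nonzero vector $x\in\{\operatorname{Re}z,\operatorname{Im}z\}$.

Normalize $|x|_A=1$, and let $\nu$ be the translate of $\mu$ by $x$. The translate by a vector $y$ has relative entropy $|y|_A^2/2$ and $\chi^2$-divergence $e^{|y|_A^2}-1$. Its total variation distance from $\mu$ is $\mathbb P(|\xi|\le|y|_A/2)$, with $\xi$ standard normal. For $y=G^tx$, the entropy is at least $\frac14$ and the distance is at least $0.27$. Both quantities are nonincreasing in time, which proves the theorem. ∎

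The diagonal entries of $A$ are at most $2$. So by [ALZ], the random scan contracts entropy for this target by $1-1/(2d)$ per update. The systematic scan is slower here by a factor of order $\kappa^2\log^2d$.

## 6. Proof of Theorem 3

The argument is by duality, in the spirit of Xu and Zikatanov [XZ]. The new ingredient is the use of triangular vector fields.

**Linear algebra.** Write $H=\Delta+\Gamma+\Gamma^\top$, with $\Delta$ diagonal and $\Gamma$ strictly lower triangular. If $y=G_Hx$, then

$$Hy=\Gamma^\top(y-x),\qquad|x|_H^2-|y|_H^2=|x-y|_\Delta^2 .$$

The map $x\mapsto x-y$ is invertible. Hence $\|G_H\|_H^2=c_H/(1+c_H)$, where $c_H=\|\Delta^{-1/2}\Gamma H^{-1/2}\|^2$. Let $c=\sup_xc_{H(x)}$. We may assume $c<\infty$, since otherwise the claimed factor is $1$.

**Reduction.** Assume $\chi^2(\nu\|\pi)<\infty$. Norms, inner products and expectations below refer to $L^2(\pi)$, where each $P_k$ is an orthogonal projection. Put

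$$f_0=d\nu/d\pi-1,\qquad f_k=P_kf_{k-1},\qquad h_k=f_{k-1}-f_k .$$

Then $\chi^2(\nu S\|\pi)=\|f_d\|^2$ and $\sum_k\|h_k\|^2=\|f_0\|^2-\|f_d\|^2$. It suffices to prove

$$\|f_d\|^2\le c\sum_k\|h_k\|^2 .\tag{17}$$

**Test functions.** Let $v_i=v_i(x_1,\dots,x_i)\in C_c^\infty(\mathbb R^i)$, and put

$$g_i=v_i\,\partial_iU-\partial_iv_i,\qquad g=\sum_ig_i .$$

The density of $\pi$ decays exponentially and $\nabla U$ grows at most linearly, so we may integrate by parts. This gives $P_ig_i=0$. It also gives $\mathbb E[g_i\varphi]=\mathbb E[v_i\partial_i\varphi]$ whenever $\varphi\in C^1$ and its gradient have polynomial growth.

For $k>i$, triangularity gives $\partial_kg_i=H_{ki}v_i$. Hence $\mathbb E[g_kg_i]=\mathbb E[v_kH_{ki}v_i]$. On the diagonal, $\mathbb E[g_i^2]=\mathbb E[H_{ii}v_i^2+(\partial_iv_i)^2]$. Summing,

$$\|g\|^2\ge\mathbb E[v^\top Hv].\tag{18}$$

These functions $g$ form a dense subspace of the mean-zero functions. Indeed, suppose $\varphi\in L^2(\pi)$ is orthogonal to all of them and depends only on $x_1,\dots,x_i$. The marginal density $p_i$ of these coordinates is positive and $C^1$, and $\int\varphi\,\partial_i(v_ip_i)\,dx=0$ for all $v_i$. So $\varphi$ does not depend on $x_i$. Descending from $i=d$, we find that $\varphi$ is constant.

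**Conclusion.** Since $f_i=P_if_i$ is orthogonal to $g_i$,

$$\langle f_d,g\rangle=\sum_i\langle f_d-f_i,g_i\rangle=-\sum_k\langle h_k,F_k\rangle,\qquad\text{where }F_k=\sum_{i<k}g_i .$$

We have $\partial_kF_k=(\Gamma v)_k$. The one-dimensional Brascamp–Lieb inequality [BL] states that $\operatorname{Var}F\le\mathbb E[(F')^2/\phi'']$ under a density $e^{-\phi}$ with $\phi''>0$. Applying it to each full conditional, and then using (18),

$$\sum_k\|F_k-P_kF_k\|^2\le\mathbb E|\Delta^{-1/2}\Gamma v|^2\le c\,\mathbb E[v^\top Hv]\le c\,\|g\|^2 .$$

Since $P_kh_k=0$, the Cauchy–Schwarz inequality gives $\langle f_d,g\rangle^2\le c\,\|g\|^2\sum_k\|h_k\|^2$. By density, (17) follows.

For a Gaussian target with precision matrix $H$, let $\nu$ be its translate by $tx$. As $t\to0$, the ratio $\chi^2(\nu S\|\pi)/\chi^2(\nu\|\pi)$ tends to $|G_Hx|_H^2/|x|_H^2$. So the constant is the best possible. ∎

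## References

- [ALZ] F. Ascolani, H. Lavenant, G. Zanella. Entropy contraction of the Gibbs sampler under log-concavity. arXiv:2410.00858.
- [Am] Y. Amit. Convergence properties of the Gibbs sampler for perturbations of Gaussians. *Ann. Statist.* 24 (1996).
- [BKM] V. Bogachev, A. Kolesnikov, K. Medvedev. Triangular transformations of measures. *Sb. Math.* 196 (2005).
- [BL] H. Brascamp, E. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22 (1976).
- [BR] A. Blanca, M. T. Rafid. Optimal mixing of the systematic scan dynamics via approximate tensorization of entropy. arXiv:2609.05750.
- [CCSW] Y. Chen, S. Chewi, A. Salim, A. Wibisono. Improved analysis for a proximal algorithm for sampling. *COLT* 2022.
- [CE] Y. Chen, R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. *FOCS* 2022.
- [GDK] A. Goyal, G. Deligiannidis, N. Kantas. Mixing time bounds for the Gibbs sampler under isoperimetry. arXiv:2506.22258.
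- [GM] J. Gaitonde, E. Mossel. Comparison theorems for the mixing times of systematic and random scan dynamics. *SODA* 2026; arXiv:2410.11136.
- [KV] Y. Kook, S. Vempala. Spectral gaps of hit-and-run and coordinate hit-and-run. arXiv:2608.16878.
- [Kw] Y. Kwon. Cost comparisons for random and deterministic scans in component-wise Markov chains. arXiv:2610.01121.
- [Liu] Y. Liu. The Poincaré inequality and quadratic transportation-variance inequalities. *Electron. J. Probab.* 25 (2020).
- [LO] F. Lörler, S. Oberdörster. Quantitative convergence of hit-and-run beyond log-concavity via variational hypocoercivity. arXiv:2611.30691.
- [Os] P. Oswald. On the convergence rate of SOR: a worst case estimate. *Computing* 52 (1994).
- [OV] F. Otto, C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. *J. Funct. Anal.* 173 (2000).
- [RS] G. Roberts, S. Sahu. Updating schemes, correlation structure, blocking and parameterization for the Gibbs sampler. *J. R. Stat. Soc. B* 59 (1997).
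- [SY] R. Sun, Y. Ye. Worst-case complexity of cyclic coordinate descent: $O(n^2)$ gap with randomized version. *Math. Program.* 185 (2021).
- [Ta] M. Talagrand. Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.* 6 (1996).
- [WW] N.-Y. Wang, L. Wu. Convergence rate and concentration inequalities for Gibbs sampling in high dimension. *Bernoulli* 20 (2014).
- [XZ] J. Xu, L. Zikatanov. The method of alternating projections and the method of subspace corrections in Hilbert space. *J. Amer. Math. Soc.* 15 (2002).
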